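# Solving Linear Programs with a Separation Oracle in Subcubic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized cutting plane method for linear programs with $d$ variables whose $n$ constraints are available only through a separation oracle. It reaches accuracy $\delta$ with $O(d\log d\log(1/\delta))$ oracle calls. When $n$ is polynomial in $d$, it uses $O(d^{2.367}\log(1/\delta))$ further arithmetic operations, and it is truly subcubic whenever $n\le 2^{d^{1-c}}$ for a constant $c>0$. The previous bound was $d^3$ for every $n$. The method is a recursive ascent on the dual of the inscribed ellipsoid problem, implemented with subspace embeddings and heavy hitters.

## 1 Introduction

Consider the linear program

$$\max_{x\in P} c^\top x,\qquad P=\{x\in\mathbb R^d:\ a_i^\top x\ge b_i \text{ for all } i\in[n]\}. \tag{1}$$

When $n\gg d$, the cost of solving (1) has two parts: accessing the constraints, and linear algebra in dimension $d$. Van den Brand, Lee, Sidford and Song [BLSS20] made the first part nearly linear for dense programs. They obtained time $\tilde O(nd+d^3)$ and asked how far the $d^3$ term can be lowered. It was reduced to $d^{2.5}$ in [BLL+21]. Both algorithms need every constraint to be written down.

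The tallest programs cannot be written down. They are given by a *separation oracle*, which returns a constraint violated by a query point, and they are solved by cutting plane methods. Here the cubic term has remained. The fastest methods make $\tilde O(d)$ oracle calls and spend about $d^2$ operations on each [LSW15, JLSW20]. Jiang, Lee, Song and Wong conjectured that $d^3$ is optimal for convex feasibility. Their reasons were that each call seems to require a dense matrix-vector product, and that the update caused by a new cut cannot be postponed.

We show that cubic time is unnecessary unless the number of constraints is essentially exponential. For polynomially many constraints, we spend $O(d^{1.367})$ amortized operations per call, even if an adversary chooses which violated constraint to return.

### 1.1 Our Results

**Definition 1.** An oracle has *complexity at most $\ell$* if the following holds. There is a fixed set $\mathcal F\subseteq\mathbb R^d$, a union of $n$ subspaces of dimension at most $p$, with $p+\log_2 n\le\ell$. On each query $x_k$, the oracle either accepts or returns a nonzero $a_k\in\mathcal F$. The algorithm does not know $\mathcal F$, and $a_k$ may depend on all queries so far.

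We call $a_k^\top x\ge a_k^\top x_k$ a *cut*. The *localization set* $\mathcal L$ consists of the points of the unit ball that satisfy all cuts so far.

A separation oracle for (1) has $p=1$. The definition also covers oracles with sparse normals, and convex constraints that each depend on few linear forms. Put

$$e(\lambda)=\begin{cases}\tfrac12\left(3+\lambda+\sqrt{(1-\lambda)^2+2}\right),&0\le\lambda\le 1/2,\\[2pt] 2+\lambda,&1/2\le\lambda\le1.\end{cases}$$

Thus $e(0)=(3+\sqrt3)/2<2.367$, $e(1/2)=2.5$, and $e(\lambda)<3$ for all $\lambda<1$.

**Theorem 2 (Main Result).** Fix $\lambda\in(0,1]$ and $\varepsilon>0$. There is a randomized algorithm which, given $\delta\in(0,1/2]$ and an oracle of complexity at most $d^\lambda$, either finds an accepted point or stops when $\mathcal L$ has smaller volume than a ball of radius $\delta$. In expectation it makes $O(d\log d\log(1/\delta))$ oracle calls and $O(d^{e(\lambda)+\varepsilon}\log(1/\delta))$ further arithmetic operations.

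**Corollary 3.** Suppose that $P$ lies in the unit ball and contains a ball of radius $r$, and that $\log_2(n+1)\le d^\lambda-1$. Given a separation oracle for $P$, we can find $x\in P$ whose value in (1) is within $\delta\|c\|_2$ of optimal. The bounds are those of Theorem 2, with $\log(1/\delta)$ replaced by $\log(2/(\delta r))$.

The stated exponents use recent bounds on rectangular matrix multiplication [Uzn26]. Strassen's algorithm already gives a truly subcubic bound for every $\lambda<1$.

The result has three limitations:

- It does not reach $d^\omega$.
- It gives no improvement for arbitrary convex sets, where $\lambda=1$. So it does not refute the conjecture of [JLSW20], but shows that a polytope witnessing it needs $2^{d^{1-o(1)}}$ facets.
- We count real arithmetic operations, including comparisons and square roots, and do not analyze numerical precision.

### 1.2 Previous Work

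**Cutting Plane Methods:** The inscribed ellipsoid method [TKE88] and the volumetric method [Vai89] need only $\tilde O(d)$ calls. Vaidya's method takes $d^{\omega+1}$ further operations, which [LSW15] and [JLSW20] reduced to $d^3$. We know of no earlier subcubic bound with a separation oracle, even for polynomial $n$. Our call bound exceeds that of [JLSW20] by at most a factor $O(\log d)$. Our potential is a form of the dual of the inscribed ellipsoid problem. Shrinking an ellipsoid in many directions at once appears in the rescaling algorithms of [HR17].

**Lewis Weights:** The weights in our potential are regularized $\ell_1$ Lewis weights. Lewis weights entered linear programming through Lee and Sidford [LS14], and a regularized version is used in [BLSS20]. We compute ours by the contraction argument of Cohen and Peng [CP15].

**Sketching and Heavy Hitters:** Sampling or sketching the steps of an optimization method is due to [CLS19, LSZ19]. Representing a covariance by a few random vectors resembles the ensemble Kalman filter [Eve94]. From [BLSS20] we take the idea of using a heavy hitter sketch only to propose candidates, which are then checked exactly so that its randomness stays hidden.

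**Inverse Maintenance:** We store low-rank corrections lazily, as in [San04, CLS19]. Layers of batched updates are also used in [JLSW20].

## 2 Overview of Approach

### 2.1 Sketching a Window of Cuts

A cutting plane method multiplies each new normal by a $d\times d$ covariance matrix. A low-rank sketch of that matrix makes a large error in norm. However, the oracle can only answer with vectors from $\mathcal F$. Any $s$ answers lie in one of $n^s$ subspaces of dimension $sp$. A sketch of dimension $\tilde O(s\ell)$ therefore preserves their Gram matrix, however adaptively they are chosen.

We design a method whose progress depends only on such Gram matrices, and we apply it recursively. Level $h$ collects $K^h$ cuts by calling level $h-1$ up to $K$ times, each time with a smaller sketch. The number of levels is constant.

### 2.2 Multilevel Dual Ascent

Each level holds a list of cuts with positive multipliers. Their *gain* bounds the decrease in log-volume from below.

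When a child returns new cuts, the parent cancels part of their sum by changing the old multipliers. The first-order effect of this change on the gain is linear in the sum, so it is represented by a point. That point is what the parent passed to the child as its center. Consequently no level ever solves a centering problem.

### 2.3 Keeping Multipliers Positive

The change to an old multiplier is a linear function of the child's output. We call these functions *tests*. The child must keep every test small, and it uses a barrier to do so. There are $\tilde O(d)$ tests, but a level with $s$ cuts brings only $O(s)$ of them near the barrier. High levels store all tests explicitly. Middle levels find the relevant ones with heavy hitters. Low levels use a low-rank approximation. Balancing these costs gives $e(\lambda)$.

## 3 Preliminaries

**Notation:** We write $W=\mathrm{Diag}(w)$, $\|v\|_\Sigma^2=v^\top\Sigma v$, and $1$ for the all-ones vector. The relation $x\approx_\epsilon y$ means $e^{-\epsilon}y\le x\le e^\epsilon y$ entrywise. The notation $\tilde O$ hides polylogarithmic factors in $d$, and "w.h.p." means with probability $1-d^{-C}$ for any chosen constant $C$. Constants may depend on $\lambda$ and $\varepsilon$. We assume $d$ is large, since otherwise the ellipsoid method suffices.

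Let $\mathcal V_r$ be the set of sums of at most $r$ elements of $\mathcal F$. It is a union of at most $n^r$ subspaces of dimension at most $rp$.

**Matrix Multiplication:** A $d^a\times d^b$ by $d^b\times d^c$ product costs $d^{\omega(a,b,c)+o(1)}$ operations, and $\omega=\omega(1,1,1)$. The function $\omega(a,b,c)$ is symmetric, monotone and convex [LR83]. It satisfies $\omega(a,b,0)=a+b$ and $\omega(a,b,c+c')\le\omega(a,b,c)+c'$. Inversion and Cholesky factorization of an $s\times s$ positive definite matrix cost $s^{\omega+o(1)}$.

**Lemma 4** ([Uzn26, Theorem 1.1 and Corollary 1.2], extending [Ope26]). For $t\ge1/2$ we have $\omega(1,1,t)\le1+t+1/(4t)$. If $a\ge b\ge c$ and $c\le ab/(a+b)$, then $\omega(a,b,c)=a+b$.

**Lemma 5** (Fast embedding; [KW11, Theorem 3.1], [FR13, Theorem 12.32]). Let $N\le d^{O(1)}$, $D\ge1$ and $\alpha\in(0,1)$. One can sample a matrix $J$ with $N$ columns and $\min\{N,\tilde O(D/\alpha^2)\}$ rows, applicable to a vector in time $\tilde O(N)$, with the following property. For any fixed collection of at most $2^D$ subspaces of dimension at most $D$, w.h.p.

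$$|\langle Jy,Jy'\rangle-\langle y,y'\rangle|\le\alpha\|y\|\|y'\|$$

whenever $y$ and $y'$ lie in the same subspace.

Here $J$ is the identity or a subsampled Hadamard matrix with random column signs. The cited results preserve the norms of $2^{O(D)}$ fixed vectors, and the form above follows by taking a net in each subspace.

**Lemma 6** (CountSketch [CCF02]). For $m\le d^{O(1)}$ and $B\geq 1$, there is a random matrix $\Pi$ with $m$ columns, $O(B\log d)$ rows and $O(\log d)$ nonzeros per column, with the following property. For any fixed $y$, w.h.p. every entry of $y$ can be estimated from $\Pi y$ to within $\|y\|/\sqrt B$, in total time $\tilde O(m+B)$.

## 4 Cutting Plane Algorithm

We state two intermediate results and derive Theorem 2 from them. They are proved in Sections 5 and 6.

### 4.1 Multilevel Dual Ascent

A *bundle* $(A,b)$ is a system $Ax\ge b$ in which each row is a positive multiple of a cut. We write $a_j^\top$ for the rows of $A$, and $\bar a=A^\top1$. For a positive semidefinite $G$ and $\beta\in[0,1]$, define the *reward*

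$$\mathcal R_\beta(G)=\inf_{w>0,\ w\ge\beta}\ \tfrac12\log\det\big(I+W^{-1/2}GW^{-1/2}\big)+\tfrac12\sum_j(w_j-\beta). \tag{2}$$

It is monotone in $G$. For $\beta>0$ the minimizer is unique (Lemma 10), and we call it the *weights of $G$*.

A *frame* $(x_0,V,U)$ consists of a point and two matrices with $d$ rows. The columns $u_i$ of $U$ are the *tests*. The gain of a bundle in this frame is

$$\mathrm{gain}(A,b)=\mathcal R_0(AVV^\top A^\top)-1^\top(Ax_0-b)-\|V^\top\bar a\|^2.$$

Fix an integer $K\ge2$. Put $\beta_0=1/6$ and

$$\beta_h=(\beta_{h-1}/2^{10})^2,\quad \eta_h=\sqrt{\beta_h}/2^9,\quad \kappa_h=\sqrt{\beta_h/32},\quad s_h=K^h,\quad r_h=2s_h,\quad \tau_h=\beta_hs_h.$$

These satisfy $\eta_h\tau_{h-1}=2\beta_hs_{h-1}$.

A frame is *valid for level $h$* if $V^\top a\ne0$ for all nonzero $a\in\mathcal F$, and

$$\sum_{i\in Q}(u_i^\top v)^2\le\|V^\top v\|^2\qquad\text{for all }v\in\mathcal V_{r_h}\text{ and }|Q|\le r_h. \tag{3}$$

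Our barrier is $\phi=\log\rho$, where $\rho(z)=1$ for $|z|\le1/2$ and

$$\rho(z)=(1-|z|)+\frac1{4(1-|z|)}\qquad\text{for }1/2<|z|<1.$$

> **Algorithm 1: $\mathrm{Ascend}_h(x_0,V,U)$**
>
> If $h=0$, query $x_0$ and return the cut, scaled so that its normal $a$ has $\|V^\top a\|=1/3$. If the oracle accepts, the whole algorithm stops.
>
> Otherwise let $(\beta,\eta,\kappa)=(\beta_h,\eta_h,\kappa_h)$ and start with the empty bundle. Repeat the following $K$ times, stopping early once $\|V^\top\bar a\|^2\ge\tau_h$. Then return $(A,b)$.
>
> 1. Let $z=U^\top\bar a$ and $\rho_i=\rho(z_i)$. The *active set* is $S=\{i:|z_i|>1/2\}$. Put
> $$\tilde V=\big[V,\ (\sqrt{\rho_i^2-1}\,u_i)_{i\in S}\big],\qquad \Sigma=\tilde V\tilde V^\top,\qquad G=A\Sigma A^\top.$$
> 2. Compute $w\ge\beta$ with $w\approx_\zeta w^*$, where $w^*$ are the weights of $G$ and $\zeta=\beta/(2K)$. For each row $j$ and each $i\in S$, put
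> $$g_j=\big((W+G)^{-1}G\big)_{jj},\qquad \gamma_i=\rho_i^2(Au_i)^\top(W+G)^{-1}Au_i.$$
> 3. Put $L=\Sigma A^\top(W+G)^{-1}$ and $R=I-LA$, and define
> $$F=[R\tilde V,\ LW^{1/2}],\qquad T=[RU\,\mathrm{Diag}(\rho),\ L],$$
> $$x'=x_0+L(g-Ax_0+b)+R\Big(4VV^\top\bar a+\sum_{i\in S}(1-\gamma_i)\phi'(z_i)u_i\Big).$$
> 4. Choose a compression $(V',U')$ of $(F,T)$, and let $(A',b')=\mathrm{Ascend}_{h-1}(x',V',U')$.
> 5. Let $\mu=\eta L^\top A'^\top1$. Multiply inequality $j$ of $(A,b)$ by $1-\mu_j$, and append $(\eta A',\eta b')$.

A *compression* is any pair such that, for all $v\in\mathcal V_{r_{h-1}}$,

$$\tfrac18\|F^\top v\|^2\le\|V'^\top v\|^2\le\tfrac12\|F^\top v\|^2,\qquad \|U'^\top v-\kappa T^\top v\|_\infty\le\frac{\|V'^\top v\|}{2\sqrt{r_{h-1}}}. \tag{4}$$

**Theorem 7 (Dual Ascent).** On a frame that is valid for level $h$, $\mathrm{Ascend}_h$ makes at most $s_h$ queries. Unless one is accepted, it returns a bundle with at most $s_h$ rows satisfying

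$$\mathrm{gain}(A,b)\ge\tau_h,\qquad\|U^\top\bar a\|_\infty<1,\qquad\|V^\top\bar a\|^2\le4\tau_h.$$

### 4.2 Frame Maintenance

Fix a constant number of levels $H$, and put $K=\lceil(4d\log d/\beta_H)^{1/H}\rceil$. Then $\tau_H\ge4d\log d$ and $s_H=O(d\log d)$.

**Theorem 8 (Frame Maintenance).** Let the oracle have complexity at most $d^\lambda$, and fix $0\le\sigma\le t$ with $\sigma+t+\lambda=1$. Suppose $V$ is an invertible $d\times d$ matrix and $U$ has no columns. Then $\mathrm{Ascend}_H(x_0,V,U)$ can be implemented correctly w.h.p. in $d^{E+1/H+o(1)}$ operations, where

$$E=\max\{\,1-t+\omega(1,1,t),\ \ 1-\sigma+\omega(1,t,\sigma)\,\}.$$

### 4.3 Proof of the Main Result

*Proof of Theorem 2.* We maintain an ellipsoid $\{x_0+Vy:\|y\|\le1\}$ containing $\mathcal L$, starting with the unit ball. A phase runs $\mathrm{Ascend}_H$ on $(x_0,V)$ with no tests. This frame is valid.

*The new ellipsoid.* Let $(A,b)$ be the output, with $s$ rows. Put

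$$C=AV,\qquad f=Ax_0-b,\qquad \Lambda_0=1^\top f+\|V^\top\bar a\|.$$

If $x_0+Vy\in\mathcal L$, then $Cy+f\ge0$, and hence $\|Cy+f\|\le1^\top(Cy+f)\le\Lambda_0$. If $\Lambda_0<0$, then $\mathcal L$ is empty and we stop.

Otherwise put $\Lambda=1+\Lambda_0$ and $M=I+C^\top C/\Lambda^2$. Every such $y$ satisfies $\|y\|^2+\|Cy+f\|^2/\Lambda^2\le2$. If $y_0$ minimizes the left side, then $(y-y_0)^\top M(y-y_0)\le2$. This defines the new ellipsoid, which we compute in $d^{\omega+o(1)}$ operations. Its volume is $2^{d/2}(\det M)^{-1/2}$ times the old volume.

*The volume drops.* Since the gain is at least $\tau_H$ and $u^2\ge u-1/4$ for all real $u$,

$$\mathcal R_0(CC^\top)\ge\tau_H+\Lambda-5/4.$$

Taking $w_j=1/s$ in (2) gives

$$\mathcal R_0(CC^\top)\le\tfrac12\log\det(I+sC^\top C)+\tfrac12\le\tfrac12\log\det M+\tfrac d2\log s+d\log\Lambda+\tfrac12.$$

We have $s\le d^2$, $\Lambda-d\log\Lambda\ge d-d\log d$ and $\tau_H\ge4d\log d$. Hence $\frac12\log\det M\ge2d\log d$, so the volume falls by a factor of at least $2^d$. Therefore $O(\log(1/\delta))$ successful phases suffice.

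*Failures.* The new ellipsoid contains $\mathcal L$ for any bundle. We discard a phase if it exceeds its time bound, attempts an undefined operation, produces a nonpositive multiplier, or fails to reduce the volume by $2^d$. Thus the algorithm never errs, and each phase succeeds with probability at least $1/2$.

*The exponent.* Take $H>1/\varepsilon$, and note that $\omega\le E$. For $\lambda\le1/2$ choose

$$t=\tfrac14\Big(1-\lambda+\sqrt{(1-\lambda)^2+2}\Big),\qquad\sigma=1-\lambda-t.$$

Then $t\ge1/2$, $0\le\sigma\le1/3\le t/(1+t)$, and $1/(4t)=2t+\lambda-1$. By Lemma 4, both terms of $E$ are at most $1+2t+\lambda=e(\lambda)$.

For $\lambda\ge1/2$ choose $\sigma=0$ and $t=1-\lambda$. The two terms are then $2+\lambda$ and $3-\lambda$, so $E=2+\lambda$. ∎

Without Lemma 4, replace $\lambda$ by $\max\{\lambda,1/2\}$ and take $\sigma=0$. This gives $E\le\max\{3-(3-\omega)t,\ 2.5\}$, which is less than $3$ when $\lambda<1$.

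*Proof of Corollary 3.* We may assume $c\neq0$. Answer an infeasible query with the normal of a violated constraint, and a feasible query with $c$. Run Theorem 2 with radius $\delta r/2$.

Let $x^*$ be optimal. The set $x^*+\frac\delta2(P-x^*)$ contains a ball of that radius, and all its points are within $\delta\|c\|_2$ of optimal. At termination one of these points has been cut off. Only a cut with normal $c$ can do this, and the corresponding feasible query has a larger value than that point. Return the best feasible query. ∎

## 5 Multilevel Dual Ascent

We first establish properties of the reward and the barrier. We then analyze one iteration of Algorithm 1.

### 5.1 Stability of the Reward

For an invertible $k\times k$ matrix $B$, put $\mathcal D(B)=\frac12\|B\|_F^2-\frac k2-\log|\det B|\ge0$. Let $\psi_\beta(y)=y^2/(2\beta)$ for $0\le y<\beta$, and $\psi_\beta(y)=y-\beta/2$ for $y\ge\beta$. This function is convex and nondecreasing, and $y-\beta/2\le\psi_\beta(y)\le y$.

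**Lemma 9.** If $C$ has rows $c_j^\top$, then

$$\mathcal R_\beta(CC^\top)=\inf_B\ \mathcal D(B)+\sum_j\psi_\beta(\|Bc_j\|).$$

In particular $\mathcal R_\beta\le\mathcal R_0$.

*Proof.* For fixed $w$, the minimum of $\mathcal D(B)+\sum_j\|Bc_j\|^2/(2w_j)$ is $\frac12\log\det(I+C^\top W^{-1}C)$. It is attained at $B=(I+C^\top W^{-1}C)^{-1/2}$. Substitute this in (2) and minimize over $w$ first. ∎

For $G=A\Sigma A^\top$ and $w>0$, define the quadratic form

$$q_{\Sigma,w}(v)=\min_\mu\ \|v-A^\top\mu\|_\Sigma^2+\|\mu\|_W^2. \tag{5}$$

The minimizer is $\mu=(W+G)^{-1}A\Sigma v$. If $\Sigma=\tilde V\tilde V^\top$ and $C=A\tilde V$, the Woodbury identity gives

$$q_{\Sigma,w}(v)=v^\top\tilde V(I+C^\top W^{-1}C)^{-1}\tilde V^\top v.$$

Write $g_j(w)=((W+G)^{-1}G)_{jj}\in[0,1]$. Then $q_{\Sigma,w}(a_j)=w_jg_j(w)$.

**Lemma 10 (Weights).** Let $\beta>0$, and put $\Psi(w)_j=\max\{\beta,q_{\Sigma,w}(a_j)^{1/2}\}$. If $w\approx_\epsilon w'$, then $\Psi(w)\approx_{\epsilon/2}\Psi(w')$. The unique minimizer $w^*$ of (2) is the fixed point of $\Psi$, and $g_j(w^*)\le w_j^*\le1$.

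*Proof.* The contraction is immediate from (5). A minimizer exists because the objective of (2) tends to infinity with $\|w\|$. The derivative of the objective in $\log w_j$ is $(w_j-g_j(w))/2$. Thus every minimizer satisfies $w_j=\max\{\beta,g_j(w)\}$, which is equivalent to $w=\Psi(w)$. ∎

Iterating $\Psi$ from $w=1$ therefore implements Line 2 with $O(\log d)$ inversions.

**Lemma 11 (Rescaling).** Let $G=G_0+\sum_i\rho_i^2p_ip_i^\top$ with $G_0\succeq0$, and let $w^*$ be its weights. Put $g^*=g(w^*)$ and $\gamma_i^*=\rho_i^2p_i^\top(W^*+G)^{-1}p_i\in[0,1]$. For every positive diagonal $D$ and positive $\tilde\rho$,

$$\mathcal R_\beta\Big(D\big(G_0+\textstyle\sum_i\tilde\rho_i^2p_ip_i^\top\big)D\Big)\ge\mathcal R_\beta(G)+\sum_jg_j^*\log D_{jj}+\sum_i\gamma_i^*\log\frac{\tilde\rho_i}{\rho_i}.$$

*Proof.* The determinant in (2) is the sum of the squares of all minors of $W^{-1/2}D[G_0^{1/2},(\tilde\rho_ip_i)_i]$. Each square is a nonnegative constant times the exponential of a linear function of $(\log w,\log D,\log\tilde\rho)$. So the objective of (2) is jointly convex in these variables.

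Bound it below by its tangent plane at $(\log w^*,0,\log\rho)$. The term in $\log w$ is nonnegative for $w\ge\beta$, by optimality of $w^*$. The remaining partial derivatives are $g^*$ and $\gamma^*$. ∎

**Lemma 12 (New Cuts).** Let $w^*$ be the weights of $A\Sigma A^\top$. Let $A'$ have $s'$ rows, and let $G'\succeq0$ satisfy $y^\top G'y\le q_{\Sigma,w^*}(A'^\top y)$ for all $y$. For $0<\eta\le1/2$, let $\tilde A$ be $A$ with the rows of $\eta A'$ appended. Then

$$\mathcal R_\beta(\tilde A\Sigma\tilde A^\top)\ge\mathcal R_\beta(A\Sigma A^\top)+\eta\mathcal R_0(G')-\beta s'/2.$$

*Proof.* Write $\Sigma=\tilde V\tilde V^\top$ and $C=A\tilde V$. Let $c_j$ and $c'_j$ be the rows of $C$ and $A'\tilde V$. The matrix $B_0=(I+C^\top(W^*)^{-1}C)^{-1/2}$ is optimal in Lemma 9 for $C$. Up to an orthogonal factor on the left, which changes nothing, every invertible $B$ equals $XB_0$ with $X\succ0$.

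The function $\frac12\|XB_0\|_F^2+\sum_j\psi_\beta(\|XB_0c_j\|)$ is convex and differentiable in $X$. After subtracting $\log\det X$, it is minimized at $X=I$, so its gradient there is $I$. Hence

$$\mathcal D(XB_0)+\sum_j\psi_\beta(\|XB_0c_j\|)\ge\mathcal R_\beta(A\Sigma A^\top)+\mathrm{tr}(X-I)-\log\det X.$$

Let $X'$ be $X$ with each eigenvalue $y$ replaced by $\min\{y,1\}$. For $0<y\le1$ we have

$$y-1-\log y\ge\tfrac12\big(\tfrac12(y^2-1)-\log y\big),$$

because the difference vanishes at $1$ and has derivative $-(1-y)^2/(2y)$. Therefore $\mathrm{tr}(X-I)-\log\det X\ge\eta\mathcal D(X')$. Each new row contributes

$$\psi_\beta(\eta\|XB_0c'_j\|)\ge\eta\|X'B_0c_j'\|-\beta/2.$$

The Gram matrix of the vectors $B_0c'_j$ dominates $G'$. Lemma 9 with $\beta=0$ completes the proof. ∎

**Lemma 13 (Barrier).** If $|z|<1$ and $\rho(z)|\Delta|\le1/40$, then $|z+\Delta|<1$ and

$$|\phi(z+\Delta)-\phi(z)|\le0.11,\qquad|\phi'(z)\Delta|\le0.1,\qquad\phi(z+\Delta)\le\phi(z)+\phi'(z)\Delta+20\rho(z)^2\Delta^2.$$

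*Proof.* The function $\rho$ is continuously differentiable, and $\rho(z)\ge1/(4(1-|z|))$. So $|\Delta|\le(1-|z|)/10$. Direct differentiation gives $|\rho'|\le4\rho^2$, and $\rho''\le32\rho^3$ away from $\pm1/2$.

Thus $|(1/\rho)'|\le4$, so $\rho$ changes by a factor of at most $10/9$ along the step. The claims follow from $|\phi'|\le4\rho$ and $\phi''\le32\rho^2$. ∎

### 5.2 Progress of One Iteration

*Proof of Theorem 7.* We use induction on $h$.

For $h=0$, apply Lemma 9 in one dimension, where $\mathcal D(B)\ge(1-|B|)^2/2$. This gives $\mathcal R_0(1/9)\ge1/3-1/18$, so the gain is at least $1/6$. The other claims follow from (3).

For $h\ge1$, define the potential

$$\Phi=\mathcal R_\beta(A\Sigma A^\top)-\sum_i\phi(z_i)-1^\top(Ax_0-b)-2\|V^\top\bar a\|^2.$$

We show that after $k$ iterations the bundle has at most $ks_{h-1}$ rows and

$$\|z\|_\infty<1,\qquad\|V^\top\bar a\|^2\le4\tau_h,\qquad\Phi\ge k\beta s_{h-1}. \tag{6}$$

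This holds for $k=0$. The norm bound in (6) implies $|S|\le16\tau_h\le s_h$. Indeed, by (3), any $m\le r_h$ active tests satisfy $m/4\le4\tau_h$.

Consider one iteration, and write $q=q_{\Sigma,w}$. For a vector $v$, put $\mu=L^\top v$ and $\xi=R^\top v=v-A^\top\mu$. By (5),

$$\|F^\top v\|^2=\|\xi\|_\Sigma^2+\|\mu\|_W^2=q(v),\qquad T^\top v=\big((\rho_iu_i^\top\xi)_i,\ \mu\big).$$

If $v\in\mathcal V_{r_{h-1}}$, then $\xi\in\mathcal V_{r_h}$, and (3) gives

$$\sum_{i\in Q}\rho_i^2(u_i^\top\xi)^2\le\|\xi\|_\Sigma^2\qquad\text{for }|Q|\le r_h. \tag{7}$$

**The child's frame is valid.** Let $v\in\mathcal V_{r_{h-1}}$. By (7) and $w\ge\beta$, any $r_{h-1}$ entries of $\kappa T^\top v$ have squared norm at most $q(v)/32\le\|V'^\top v\|^2/4$. By (4), replacing $\kappa T$ with $U'$ changes these entries by a vector of norm at most $\|V'^\top v\|/2$. This proves (3) for the child.

Also, $q(a)=0$ forces $\mu=0$ and $V^\top a=0$. So $V'^\top a\ne0$ for nonzero $a\in\mathcal F$, and the induction hypothesis applies.

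**The step is small.** From now on let $\bar a'=A'^\top1$ and $v=\eta\bar a'$, so that $\mu$ is the vector in Line 5. A superscript $+$ denotes values after the iteration. Then $\bar a^+=\bar a+\xi$ and $z^+=z+\Delta$, where $\Delta=U^\top\xi$.

The child's guarantees and (4) give $\|\kappa T^\top\bar a'\|_\infty\le3/2$. Therefore

$$|\mu_j|,\ \rho_i|\Delta_i|\ \le\ \frac{3\eta}{2\kappa}\le\frac1{40}.$$

All multipliers remain positive, and $\|z^+\|_\infty<1$ by Lemma 13. Next,

$$\|V^\top\xi\|^2\le q(v)\le8\eta^2\|V'^\top\bar a'\|^2\le32\eta^2\tau_{h-1}\le\tau_h. \tag{8}$$

The loop had not stopped, so $\|V^\top\bar a\|^2<\tau_h$. Hence $\|V^\top\bar a^+\|^2\le4\tau_h$.

It follows that $Q=S\cup S^+$ has at most $r_h$ elements. Write

$$\Sigma=\Big(VV^\top-\sum_{i\in Q}u_iu_i^\top\Big)+\sum_{i\in Q}\rho_i^2u_iu_i^\top, \tag{9}$$

and likewise for $\Sigma^+$. By (3), the bracket is nonnegative as a quadratic form on $\mathcal V_{r_h}$. This set contains the span of the rows of $A$ and $A'$.

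**The form $q$ is stable.** Put $\epsilon=0.11$ and $D=\mathrm{Diag}(1-\mu)$, so that $|\log D_{jj}|\le\epsilon$. By (9) and Lemma 13, the forms $\Sigma^+$ and $\Sigma$ agree on $\mathcal V_{r_h}$ up to a factor $e^{2\epsilon}$.

Let $\tilde w$ be the weights of $DA\Sigma^+A^\top D$. In (5), replacing $A$ by $DA$ is the same as replacing $w$ by $D^{-2}w$. So $\tilde w$ is the fixed point of the map

$$y\mapsto\Big(\max\big\{\beta,\ D_{jj}\,q_{\Sigma^+,D^{-2}y}(a_j)^{1/2}\big\}\Big)_j.$$

This map agrees with $\Psi$ up to a factor $e^{2\epsilon}$. Both maps are $1/2$-contractions, so $\tilde w\approx_{4\epsilon}w^*$. Thus $D^{-2}\tilde w\approx_{6\epsilon+\zeta}w$. Since $e^{6\epsilon+\zeta}\le2$, every $v'$ in the row span of $A'$ satisfies

$$q_{\Sigma^+,D^{-2}\tilde w}(v')\ge q(v')/2\ge\|V'^\top v'\|^2. \tag{10}$$

**The potential increases.** Put $G'=A'V'V'^\top A'^\top$. By (10), we may apply Lemma 12 to the rows $DA$ and the matrix $\Sigma^+$. By (9), we may then apply Lemma 11 with $p_i=Au_i$ for $i\in Q$. The increase in the reward is therefore at least

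$$\eta\mathcal R_0(G')-\frac{\beta s_{h-1}}2+\sum_jg_j^*\log(1-\mu_j)+\sum_{i\in Q}\gamma_i^*\big(\phi(z_i^+)-\phi(z_i)\big).$$

We now use $\log(1-\mu_j)\ge-\mu_j-\mu_j^2$, Lemma 13 and $\gamma_i^*\le1$. Since $\phi'(z_i)=0$ for $i\notin S$, we obtain

$$\Phi^+-\Phi\ge\eta\mathcal R_0(G')-\frac{\beta s_{h-1}}2+\Theta_1-\Theta_2,$$

where

$$\Theta_1=-\eta1^\top(A'x_0-b')-\mu^\top(g^*-Ax_0+b)-\xi^\top\Big(4VV^\top\bar a+\sum_{i\in S}(1-\gamma_i^*)\phi'(z_i)u_i\Big),$$

$$\Theta_2=\sum_jg_j^*\mu_j^2+20\sum_{i\in Q}\rho_i^2\Delta_i^2+2\|V^\top\xi\|^2.$$

Suppose $g^*,\gamma^*$ are replaced by the computed values $g,\gamma$. Then $\Theta_1$ becomes exactly $-\eta1^\top(A'x'-b')$, by the definition of $x'$.

To bound the cost of this replacement, note that $g_j=1-w_j((W+G)^{-1})_{jj}$ and $w\approx_\zeta w^*$. So each $g_j^*$ and $\gamma_i^*$ changes by at most $3\zeta$. There are at most $s_h$ terms of each kind, with coefficients $|\mu_j|\le1/40$ and $|\phi'(z_i)\Delta_i|\le0.1$. The total error is at most $\zeta s_h=\beta s_{h-1}/2$.

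For $\Theta_2$, use $g_j^*\le w_j^*\le2w_j$ together with (7) and (8):

$$\Theta_2\le22\,q(v)\le176\eta^2\|V'^\top\bar a'\|^2\le\eta\|V'^\top\bar a'\|^2.$$

Combining these estimates, with the gain measured in the child's frame,

$$\Phi^+-\Phi\ge\eta\cdot\mathrm{gain}(A',b')-\beta s_{h-1}\ge\eta\tau_{h-1}-\beta s_{h-1}=\beta s_{h-1}.$$

This proves (6).

**Conclusion.** Apply Lemma 11 to the final bundle, with $D=I$ and $\tilde\rho=1$. Together with Lemma 9, this gives

$$\mathcal R_0(AVV^\top A^\top)\ge\mathcal R_\beta(A\Sigma A^\top)-\sum_i\phi(z_i).$$

Hence $\mathrm{gain}(A,b)\ge\Phi+\|V^\top\bar a\|^2$. If all $K$ iterations were run, then $\Phi\ge\tau_h$. If the loop stopped early, then $\Phi\ge0$ and $\|V^\top\bar a\|^2\ge\tau_h$. In both cases the gain is at least $\tau_h$. ∎

## 6 Frame Maintenance

We now prove Theorem 8. Put $h_0=\lfloor\sigma H\rfloor$ and $h_1=\lfloor tH\rfloor$. A level $h$ is *low* if $h\le h_0$, *middle* if $h_0<h\le h_1$, and *high* otherwise.

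Write $\nu=h/H$, so that $s_h=d^{\nu+o(1)}$. A child has at most $s_h$ more tests than its parent, so every frame has $\tilde O(d)$ tests.

### 6.1 Sketching Frames

Put $\alpha_h=1/(2\sqrt{r_{\min\{h,h_0\}}})$, and note that $\alpha_h\le\alpha_{h-1}<1/2$. With each frame at level $h$ we store $V$ and a matrix $Y$. The columns $y_i$ of $Y$ have norm at most $1$, and

$$\|U^\top v-Y^\top V^\top v\|_\infty\le\alpha_h\|V^\top v\|\qquad\text{for all }v\in\mathcal V_{r_h}. \tag{11}$$

At the top level, $Y$ has no columns.

**Lemma 14 (Compression).** Suppose (11) holds for a frame at level $h$. W.h.p., the construction below gives a compression for which (11) holds at level $h-1$. The matrix $V$ of every frame at level $h$ has at most $d^{\min\{1,\nu+1-t\}+o(1)}$ columns.

*Proof.* The vector $F^\top v$ has three blocks: $V^\top\xi$, then $(\sqrt{\rho_i^2-1}\,u_i^\top\xi)_{i\in S}$, then $W^{1/2}\mu$. Let $e_i$ denote a standard basis vector. Define $\tilde Y$ with one column for each column of $T$:

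- For a test $i\notin S$, the column is $(y_i,0,0)$.
- For a test $i\in S$, the column is $\big(y_i,\sqrt{(\rho_i-1)/(\rho_i+1)}\,e_i,\,0\big)$.
- For column $j$ of $L$, the column is $(0,0,e_j/\sqrt{w_j})$.

All these columns have norm at most $\beta^{-1/2}$. For $v\in\mathcal V_{r_{h-1}}$, the only error in $\tilde Y^\top F^\top v$ comes from replacing $u_i^\top\xi$ by $y_i^\top V^\top\xi$. In particular, the error is not multiplied by $\rho_i$. So (11) gives

$$\|T^\top v-\tilde Y^\top F^\top v\|_\infty\le\alpha_h\|F^\top v\|.$$

The set $F^\top\mathcal V_{r_{h-1}}$ is a union of subspaces. Extend each of them by one column of $\tilde Y$, in every possible way. Draw a fresh $J$ from Lemma 5 for the resulting collection, with accuracy $\alpha_{h-1}$ and $D=\tilde O(r_{h-1}d^\lambda)$. Set

$$V'=\tfrac12FJ^\top,\qquad Y'=2\kappa J\tilde Y.$$

The first part of (4) holds, and the columns of $Y'$ have norm at most $1$. Moreover,

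$$\|\kappa T^\top v-Y'^\top V'^\top v\|_\infty\le\kappa\big(\alpha_h+\alpha_{h-1}\beta^{-1/2}\big)\|F^\top v\|\le\alpha_{h-1}\|V'^\top v\|. \tag{12}$$

The last step uses $\kappa\|F^\top v\|\le\frac12\sqrt\beta\,\|V'^\top v\|$.

If level $h-1$ is low, put $U'=V'Y'$. Then (11) is trivial for the child, and (12) is the second part of (4). Otherwise put $U'=\kappa T$. Then the second part of (4) is trivial, and (12) is (11) for the child.

Finally, $V'$ has at most $\tilde O(r_{h-1}d^\lambda/\alpha_{h-1}^2)\le s_{h-1}d^{\lambda+\sigma+o(1)}$ columns, and $\lambda+\sigma=1-t$. It also has at most $2s_h$ more columns than $V$, and hence $\tilde O(d)$ in total. ∎

### 6.2 Finding the Active Tests

An iteration needs $U$ only to find $S$, the entries $z_S$ and the columns $U_S$. At low levels we obtain these from $U=VY$. At high levels, and at level $h_1$ if it is a middle level, we store $U$ explicitly. It remains to treat the middle levels.

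**Lemma 15 (Active Tests).** At a middle level, $S$, $z_S$ and $U_S$ can be computed exactly w.h.p. in $d^{\omega(1,t,\nu)+o(1)}$ operations per iteration. This requires $\tilde O(d^2)$ preprocessing for each frame at level $h_1$.

*Proof.* Let $U^\circ$ be the test matrix of the enclosing call at level $h_1$, and let $s^\circ=s_{h_1}\le d^{t+o(1)}$. Each enclosing call at a level $j\in(h,h_1]$ stores its current $L$, $A$ and $\rho_S$. Its matrix $R_j=I-LA$ is a correction of rank at most $s^\circ$.

Unroll the recurrence $U'=\kappa[RU\,\mathrm{Diag}(\rho),L]$. Each column of $U$ is a known scalar times $R_{h+1}\cdots R_j\,u$. Either $j=h_1$ and $u$ is a column of $U^\circ$, or $u$ is a column of the matrix $L$ at level $j+1$.

We can therefore form any $s_h$ columns of $U$ with a constant number of products of shape $d\times s^\circ\times s_h$. We can also compute all the vectors $(R_{h+1}\cdots R_j)^\top\bar a$ in $O(ds^\circ)$ operations. After that, any one entry of $z$ costs $O(d)$.

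Call a column *ordinary* if it comes from $U^\circ$ and is inactive at all the levels in $(h,h_1]$. At most $4s^\circ$ columns are not ordinary, and we evaluate their entries of $z$ directly. All ordinary columns have the same scalar $\kappa^\circ$. Put

$$y=\kappa^\circ(U^\circ)^\top(R_{h+1}\cdots R_{h_1})^\top\bar a.$$

Then $y_i=z_i$ for ordinary $i$. For the other columns of $U^\circ$ we have $|y_i|\le|z_i|$, since $\rho\ge1$.

Every compression above this frame used $U'=\kappa T$. The validity argument in Section 5.2 then proves (3) and (7) with no restriction on $|Q|$. Hence

$$\|y\|^2\le\|z\|^2\le4\tau_h\le s^\circ.$$

In preprocessing, draw $\Pi$ from Lemma 6 with $B=64s^\circ$ and form $\Pi(U^\circ)^\top$. We can then estimate all entries of $y$ to within $1/8$ in $\tilde O(ds^\circ)$ operations. The entries whose estimates have absolute value at least $3/8$ include every ordinary active test, and there are at most $16s^\circ$ of them. We evaluate these exactly and keep those that are active.

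When the estimates are correct, the output is the exact set $S$, which does not depend on $\Pi$. Compare the execution with one that computes $S$ directly. The vectors $y$ in that execution are independent of $\Pi$. By a union bound, the two executions agree w.h.p. ∎

### 6.3 Running Time

*Proof of Theorem 8.* Correctness follows from Lemmas 14 and 15 and a union bound over $\tilde O(d)$ iterations.

Level $h\geq 1$ performs at most $K^{H-h+1}=d^{1-\nu+1/H+o(1)}$ iterations in total. Put $k=d^{\min\{1,\nu+1-t\}}$. Up to factors $d^{o(1)}$, this bounds both $s_h$ and the number of columns of $F$.

We never form $\Sigma$ or $R$. Instead we compute

$$C=A\tilde V,\qquad G=CC^\top,\qquad L=\tilde VC^\top(W+G)^{-1},\qquad R\tilde V=\tilde V-LC.$$

These matrices, the weights, $g$, $\gamma$ and $x'$ take $O(\log d)$ products and inversions of shape at most $d\times k\times s_h$. Applying $J$ to the rows of $F$ and the columns of $\tilde Y$ costs $d^{1+o(1)}k$.

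At low levels, computing $z=Y^\top V^\top\bar a$ and $U_S=VY_S$ fits within the same bound. At high levels we have $k=d$. The bound then also covers computing $z$, forming $T$, and the preprocessing in Lemma 15.

Apart from the queries of Lemma 15, level $h$ therefore costs $d^{1+f(\nu)+1/H+o(1)}$, where

$$f(\nu)=\omega\big(1,\min\{1,\nu+1-t\},\nu\big)-\nu.$$

This bound also covers level $0$. For $\nu\ge t$, splitting the product gives $f(\nu)\le f(t)$. On $[0,t]$ the function $f$ is convex, and $f(0)=2-t\le f(t)$. So $f(\nu)\le\omega(1,1,t)-t$ for every $\nu$, which gives the first term of $E$.

At middle levels we have $\nu\ge\sigma$, and so $\omega(1,t,\nu)-\nu\le\omega(1,t,\sigma)-\sigma$. The queries of Lemma 15 thus give the second term of $E$. ∎

## 7 Open Problems

Can the exponent for polynomial $n$ be lowered from $(3+\sqrt3)/2$ to $\omega$? In our method, the gap comes from the tests. With $\sigma=0$ and the cost of Lemma 15 ignored, Theorem 8 would give $d^{\omega+o(1)}$ as $\lambda\to0$ and $H\to\infty$. A faster way to retrieve one exact test after many low-rank corrections would improve the exponent directly.

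We also do not know whether the term $d^2\log n$ is necessary, or how many bits of precision the method needs. Finally, our result concerns the linear algebra and not the cost of the oracle. It leaves open the question from [BLSS20] of replacing $nd$ by $\mathrm{nnz}(A)$ for explicit programs.
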